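\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Cset}{\mathbb{C}}
\newcommand{\Fset}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cov}{cov}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}

\title{{\bf Communication Complexity Is Subpolynomial in the Rank}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The log-rank conjecture of Lov\'asz and Saks asserts that the deterministic communication complexity of a Boolean matrix of real rank $r$ is polynomial in $\log r$. The best previously known upper bound is $O(\sqrt{r})$. We prove an upper bound of $r^{o(1)}$. Equivalently, every Boolean matrix of real rank $r$ has a monochromatic rectangle of density $2^{-r^{o(1)}}$. It follows that a graph whose adjacency matrix has rank $r$ has chromatic number at most $2^{r^{o(1)}}$. It also follows that the low-rank pseudo-random Boolean matrices behind the large nearly orthogonal sets over finite fields have no counterpart in characteristic zero. The proof uses quantum entropy, ultraproducts, and a dimension-free inequality for the trace norm of a product of polynomials.
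\end{abstract}

\section{Introduction}

For a matrix $M$ with entries in $\{0,1\}$, let $D(M)$ denote its deterministic communication complexity. This is the least number of bits that two players, one holding a row and the other a column, must exchange in the worst case to determine the corresponding entry. A rectangle of $M$ is a submatrix, its density is the fraction of the entries of $M$ that it contains, and it is called monochromatic if all its entries are equal. Ranks are taken over $\R$ unless another field is named.

Two simple bounds relate $D(M)$ to the rank $r$ of $M$. A protocol that uses $c$ bits partitions $M$ into at most $2^c$ monochromatic rectangles, so $D(M) \geq \log_2 r$~\cite{MS82}. In the other direction, $M$ has at most $2^r$ distinct rows, so $D(M) \leq r+1$.

In 1988, Lov\'asz and Saks~\cite{LS88} conjectured that $D(M) \leq (\log r)^{O(1)}$. The largest known gap between $D(M)$ and $\log r$ is quadratic. It is due to G\"o\"os, Pitassi, and Watson~\cite{GPW18}, up to logarithmic factors that were removed by Pabbaraju~\cite{Pab26}. As for upper bounds, Kotlov~\cite{Kot97} improved the constant in the linear bound, and Ben-Sasson, Lovett, and Ron-Zewi~\cite{BLR12} derived a bound of $O(r/\log r)$ from the polynomial Freiman--Ruzsa conjecture. Lovett~\cite{Lov16} proved that $D(M) \leq O(\sqrt{r} \log r)$, and Sudakov and Tomon~\cite{ST} sharpened this to $O(\sqrt{r})$. The last two proofs are based on discrepancy, and the discrepancy of a matrix of rank $r$ can be as small as $O(1/\sqrt r)$.

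The problem is sensitive to the characteristic of the field. A set $\calA \subseteq \Fset^d$ is called $k$-nearly orthogonal if, with respect to the standard bilinear form, none of its vectors is self-orthogonal and among any $k+1$ of them some two are orthogonal. Building on~\cite{AS99,CH24}, Haviv, Mattheus, Milojevi\'c, and Wigderson~\cite{HMMW} constructed such sets of size $d^{\Omega(k/\log k)}$ in $\Fset_p^d$, for every fixed prime $p$ and all $d \geq k \geq 2$. Their construction starts from the orthogonality graph of $\Fset_p^t$. Its adjacency matrix has rank $t^{O(1)}$ over $\Fset_p$, and yet all its monochromatic rectangles have density $2^{-\Omega(t)}$. The upper bounds listed above do not exclude a Boolean matrix with the same two properties over the reals.

\subsection{Our Contribution}

We show that communication complexity grows more slowly than every power of the rank.

\begin{theorem}\label{thm:IntroCC}
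For every $\eps>0$ there exists a constant $C = C(\eps)$, such that every Boolean matrix $M$ of rank $r$ satisfies
\[ D(M) \leq C \cdot r^{\eps}. \]
\end{theorem}

By a reduction of Nisan and Wigderson~\cite{NW95}, this follows from the next theorem, which rules out the real matrix just described.

\begin{theorem}\label{thm:IntroRect}
For every $\eps>0$ there exists a constant $C = C(\eps)$, such that every Boolean matrix of rank $r$ has a monochromatic rectangle of density at least $2^{-C \cdot r^{\eps}}$.
\end{theorem}

We record two consequences.

\begin{corollary}\label{cor:Intro}
For every $\eps>0$ and every integer $s$, there exists a constant $C$ for which the following holds.
\begin{enumerate}
\item A graph whose adjacency matrix has rank $r$ has chromatic number at most $2^{C \cdot r^\eps}$.
\item If $\Fset$ has characteristic zero and $\calA \subseteq \Fset^d$ is a $k$-nearly orthogonal set whose inner products take at most $s$ distinct values, then $|\calA| \leq k \cdot 2^{C \cdot d^\eps}$.
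\end{enumerate}
\end{corollary}
\noindent
In contrast to the second item, the sets of~\cite{HMMW} for $k=d$ have size $2^{\Omega(d)}$ and at most $p$ distinct inner products. That item is of interest for fields such as $\Cset$, since over $\R$ the usual bound on few-distance sets applies.

The proof of Theorem~\ref{thm:IntroRect} exploits the fact that the entrywise square of a sign matrix has rank one. We show that once we pass to a suitable rectangle of density $2^{-r^{\eps}}$, squaring cannot make a matrix negligible in trace norm, on the scale given by its factorization norm $\gamma_2$ (Theorem~\ref{thm:General}). Hence $\gamma_2$ is bounded on a large rectangle, and a theorem of Balla, Hambardzumyan, and Tomon~\cite{BHT} completes the argument.

To analyze squaring, we view the rows as vectors $x$ that solve a system of quadratic equations $x \otimes x \in W$, and the columns as solutions of $y \otimes y \in W^\perp$. An entropy argument shows that $N$ random rows are all correlated, by $N^{-O(1/\eps)}$, with a single approximate solution (Proposition~\ref{prop:local}). This is where the bound on the rank is essential. We split this solution into parts according to the rows on which they depend, and turn these parts into functions of independent variables (Proposition~\ref{prop:typical}). After the same is done for the columns, the leading parts of the two solutions give polynomials that nearly satisfy an impossible quadratic identity. The contradiction comes from a lower bound on the trace norm of a product of polynomials (Theorem~\ref{thm:product}).

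Several of these steps have precedents. The entropy argument is of the kind used in quantum de Finetti theorems~\cite{BH13}, and Barak, Kothari, and Steurer~\cite{BKS17} connected the log-rank problem with finding rank-one matrices in a subspace. Lemma~\ref{lemma:AH} is a finite version of the Aldous--Hoover theorem~\cite{Ald81,Hoo79}. Theorem~\ref{thm:product} is a trace-norm analogue of inequalities of Enflo~\cite{Enf87} and of Beauzamy, Bombieri, Enflo, and Montgomery~\cite{BBEM}, and ultraproducts of polynomial rings were used in a similar spirit in~\cite{ESS19}.

Because the proof uses compactness, it gives no explicit value of $C(\eps)$. The log-rank conjecture itself remains open, as do the gaps left in~\cite{HMMW} for nearly orthogonal sets with unrestricted inner products.

\section{Trace Norms of Products}\label{sec:2}

The goal of this section is the inequality for products of polynomials. We first fix the conventions used in the rest of the paper.

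\subsection{Kernels and Fidelity}

Probability spaces are finite. Hilbert spaces are complex, with inner products linear in the first argument, and they are finite-dimensional unless they are ultraproducts. We write $|v|$ for the norm of a vector, and $\|A\|$, $\|A\|_2$, and $\|A\|_1$ for the operator, Hilbert--Schmidt, and trace norms of an operator.

A kernel is a function $K$ on a product $X \times Y$ of probability spaces. Its trace norm $\|K\|_1$ is that of the matrix with entries $\sqrt{\Pr[x]\Pr[y]} \cdot K(x,y)$. Its factorization norm $\gamma_2(K)$ is the minimum of $\max|a| \cdot \max |b|$ over all representations $K(x,y) = \langle a(x),b(y) \rangle$. The norm $\gamma_2$ is submultiplicative under pointwise products and satisfies $\|K\|_1 \leq \gamma_2(K)$.

For a random vector $a$, put $\cov(a) = \E[aa^*]$. The fidelity of positive semidefinite operators $\rho$ and $\sigma$ is $F(\rho,\sigma) = \|\rho^{1/2}\sigma^{1/2}\|_1$. When their traces are $1$, we also use the entropy $\Ent(\rho) = -\tr(\rho \ln \rho)$ and the relative entropy $\Ent(\rho \,\|\, \sigma) = \tr (\rho (\ln \rho - \ln \sigma))$. The following facts are standard (see, e.g.,~\cite{Wat18}).

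\begin{itemize}
\item[(F1)] The kernel $\langle a(x),b(y) \rangle$ has trace norm $F(\cov a,\cov b) \leq (\E|a|^2 \cdot \E|b|^2)^{1/2}$. If $a$ and $b$ are defined on the same probability space, then $\E|\langle a,b \rangle| \leq F(\cov a, \cov b)$.
\item[(F2)] Fidelity is monotone and subadditive in each argument, and it does not decrease under partial traces. In particular, $|F(\rho,\sigma)-F(\rho',\sigma)| \leq (\|\rho-\rho'\|_1 \cdot \tr \sigma)^{1/2}$.
\item[(F3)] $\Ent(\rho \,\|\, \sigma) \geq \frac12 \|\rho-\sigma\|_1^2$ and $\Ent(\rho \,\|\, \sigma) \geq -2 \ln F(\rho,\sigma)$.
\end{itemize}

\begin{lemma}\label{lemma:filter}
Let $\rho$ and $\sigma$ be positive semidefinite operators of trace at most $1$, and put $f = F(\rho,\sigma)$.
\begin{enumerate}
\item\label{itm:C} There exists $0 \preceq C \preceq I$ with $C \rho C \preceq \sigma$ and $\tr(\rho C) \geq f^2/4$.
\item\label{itm:Theta} For every $\delta \in (0,1]$, there exists $\delta I \preceq \Theta \preceq \delta^{-1} I$ such that $\tr(\rho \Theta)$ and $\tr(\sigma \Theta^{-1})$ are at most $f+3\delta$. There is also an orthogonal projection $\Pi$ such that $\tr(\rho(I-\Pi))$ and $\tr(\sigma \Pi)$ are at most $f+3\delta$.
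\end{enumerate}
\end{lemma}

\begin{proof}
We may work on the range of $\rho+\sigma$. For $\rho' \succ 0$ and $\sigma' \succeq 0$, the operator
\[ \Theta = \rho'^{-1/2} (\rho'^{1/2} \sigma' \rho'^{1/2})^{1/2} \rho'^{-1/2} \]
satisfies $\Theta \rho' \Theta = \sigma'$ and $\tr(\rho' \Theta) = F(\rho',\sigma')$. If $\Theta v = \lambda v$, then $\lambda^2 \langle \rho' v,v \rangle = \langle \sigma' v,v \rangle$.

For Item~\ref{itm:C}, assume that $f>0$, and take $\delta = f/2$, $\rho' = \rho+\delta^2 \sigma$, and $\sigma' = \sigma$. Then $\Theta \preceq \delta^{-1} I$ and $\tr(\rho \Theta) \geq f-\delta$, so $C = \delta \Theta$ is as required. For Item~\ref{itm:Theta}, take $\rho' = \rho+\delta^2\sigma$ and $\sigma' = \sigma+\delta^2 \rho$. The eigenvalues of $\Theta$ lie in $[\delta,\delta^{-1}]$, and $\tr(\sigma' \Theta^{-1}) = \tr(\rho' \Theta) \leq f+3\delta$ by~(F2). Let $\Pi$ be the spectral projection of $\Theta$ for $(0,1]$.
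\end{proof}

\paragraph*{Ultraproducts.}
Many of our statements concern sequences of objects, whose index we suppress. We fix a non-principal ultrafilter on the indices. Limits and the notation $o(1)$ refer to this ultrafilter, and an assertion about a sequence is required to hold only on a set of indices that belongs to it. The words constant and bounded mean independent of the index and bounded uniformly in it. An event is called non-negligible if its probability has a positive limit. The ultraproduct of a sequence of normed spaces consists of the bounded sequences modulo those of norm $o(1)$. It is complete, and it is a Hilbert space or a $C^*$-algebra whenever the factors are.

\subsection{Products of Polynomials}

Let $T$ and $T'$ be Hilbert spaces. A form of bidegree $(p,q)$ is an operator $T^{\otimes p} \to T'^{\otimes q}$ that is invariant under permutations of the factors on either side. The product $PQ$ of two forms is obtained by symmetrizing $P \otimes Q$ on both sides. This is the ordinary product of polynomials in two groups of variables, and it satisfies $\|PQ\|_1 \leq \|P\|_1 \|Q\|_1$. We prove a reverse inequality.

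\begin{theorem}\label{thm:product}
For every integer $d$ there exists a constant $c>0$, such that for all $T$ and $T'$ and all forms $P$ and $Q$ of degree at most $d$ on each side,
\[ \|PQ\|_1 \geq c \cdot \|P\|_1 \cdot \|Q\|_1. \]
\end{theorem}

The proof takes place in the ultraproduct with respect to the trace norm. Consider an element $K$ of this ultraproduct, represented by operators between tensor products with a fixed number of factors. We call the factors the input and output legs of $K$. A test on a set $B$ of legs is a sequence $A$ of operators from the output legs of $B$ to its input legs, bounded in operator norm. For a test on all the legs, put $\langle A,K \rangle = \lim \tr(AK)$.

Let $\pi$ be a partition of the legs into nonempty blocks. A $\pi$-state is a product $\varphi = \bigotimes_{B \in \pi} \varphi_B$, where $\varphi_B$ is a positive semidefinite operator of bounded trace on the input legs of $B$. We say that $K$ is
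\begin{itemize}
\item $\pi$-regular if it lies in the closure of the set of elements $k\varphi^{1/2}$, where $\|k\|_2$ is bounded and $\varphi$ is a $\pi$-state, and
\item $\pi$-singular if $K = EG$, where $\|E\|_2$ and $\|G\|_2$ are bounded and $\|G \varphi^{1/2}\|_1 = o(1)$ for every $\pi$-state $\varphi$.
\end{itemize}

\begin{lemma}\label{lemma:lebesgue}
Every $K$ is, in a unique way, the sum of a $\pi$-regular element $K^\pi$ and a $\pi$-singular element, and the map $K \mapsto K^\pi$ is linear. If a partition $\pi$ of the legs of $P \otimes Q$ induces the partitions $\pi_P$ and $\pi_Q$ on the legs of $P$ and of $Q$, then
\[ (P \otimes Q)^\pi = P^{\pi_P} \otimes Q^{\pi_Q}. \]
\end{lemma}

\begin{proof}
Any two $\pi$-states are dominated by a third one, and $\varphi \preceq \varphi'$ implies that $\varphi^{1/2} = C\varphi'^{1/2}$ for a contraction $C$. Hence the regular elements form a linear space. So do the singular ones, as is seen by taking the direct sum of the intermediate spaces of two factorizations.

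For existence, write $K = EG$ with $\|E\|_2$ and $\|G\|_2$ bounded. In the Hilbert--Schmidt ultraproduct, project $G$ onto the closure of the space of all $C\varphi^{1/2}$ with $\|C\|$ bounded and $\varphi$ a $\pi$-state. The remainder $G'$ satisfies $\tr(C^* G' \varphi^{1/2}) = o(1)$ for all such $C$ and $\varphi$, which means that $\|G'\varphi^{1/2}\|_1 = o(1)$.

For uniqueness, suppose that $K=EG$ is singular and lies within $\eps$ of $k\varphi^{1/2}$. Since $F(\varphi,G^*G) = \|G\varphi^{1/2}\|_1 = o(1)$, Lemma~\ref{lemma:filter} gives projections $\Pi$ with $\|\varphi^{1/2}(I-\Pi)\|_2 = o(1)$ and $\|G\Pi\|_2 = o(1)$. Then $K\Pi = 0$ and $\|K-K\Pi\|_1 \leq \eps$. Thus an element that is both regular and singular is zero.

Finally, $P^{\pi_P} \otimes Q^{\pi_Q}$ is $\pi$-regular, because the product of a $\pi_P$-state and a $\pi_Q$-state is a $\pi$-state. The partial trace of a $\pi$-state over the legs of $Q$ is a $\pi_P$-state. By~(F2), the tensor product of a $\pi_P$-singular element with any element is therefore $\pi$-singular. The same holds with $P$ and $Q$ exchanged.
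\end{proof}

The next lemma splits a test that acts on both factors of a tensor product.

\begin{lemma}\label{lemma:split}
Let $\pi$ be a partition of the legs of $P \otimes Q$, where $P$ is $\pi_P$-regular and $Q$ is $\pi_Q$-regular. Suppose that tests $A_B$ on the blocks satisfy $\langle \bigotimes_{B \in \pi} A_B, P \otimes Q \rangle \neq 0$. If a block $B$ consists of a nonempty set $B_1$ of legs of $P$ and a nonempty set $B_2$ of legs of $Q$, then $A_B$ can be replaced by a product of a test on $B_1$ and a test on $B_2$ so that the value remains nonzero.
\end{lemma}

\begin{proof}
Let $A$ be the product of the other tests, and let $R$ be the contraction of $P \otimes Q$ with $A$. It is an element with legs $B$ that depends continuously on $P$ and $Q$.

We claim that $R$ lies in the closed span of the products $R_1 \otimes R_2$, where $R_i$ has legs $B_i$. By continuity, we may assume that $P = k(\varphi_1 \otimes \varphi)^{1/2}$ and $Q = k'(\varphi_2 \otimes \varphi')^{1/2}$, where $\varphi_i$ acts on the inputs of $B_i$. Then $R = R_0 (\varphi_1 \otimes \varphi_2)^{1/2}$, where $R_0$ is the contraction of $k \otimes k'$ with $(\varphi \otimes \varphi')^{1/2}A$. View $R_0$ as a matrix whose rows are indexed by the legs $B_1$ and whose columns are indexed by the legs $B_2$. It is a product of three matrices of bounded Hilbert--Schmidt norm, so its trace norm is bounded. It is therefore within $O(t^{-1/2})$ of a matrix of rank $t$ in the Hilbert--Schmidt norm. Multiplying by $(\varphi_1 \otimes \varphi_2)^{1/2}$ proves the claim. We may thus write $R = \sum_j R^{(j)}$, where $\sum_j \|R^{(j)}\|_1 < \infty$ and each $R^{(j)}$ is a finite sum of products.

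Let $H_i$ be the direct sum of the input space and the output space of $B_i$, so that tests are corners of operators on $H_i$ or on $H_1 \otimes H_2$. Let $\mathfrak{A}_i$ be the ultraproduct of the algebras of operators on $H_i$, acting by left multiplication on the Hilbert--Schmidt ultraproduct $\calH_i$. Define $\mathfrak{A}$ and $\calH \supseteq \calH_1 \otimes \calH_2$ in the same way from $H_1 \otimes H_2$. As a functional on $\mathfrak{A}$, each $R^{(j)}$ is a finite sum of functionals $Z \mapsto \langle Z \xi, \eta \rangle$ with $\xi,\eta \in \calH_1 \otimes \calH_2$.

Let $\bar A$ be the compression of $A_B$ to $\calH_1 \otimes \calH_2$. Pairing $\bar A$ with two vectors of $\calH_2$ gives an element of $\mathfrak{A}_1$, namely a partial trace of $A_B$ against an operator of bounded trace norm. The same holds with the indices exchanged. Hence $\bar A$ commutes with the commutants of $\mathfrak{A}_1$ on $\calH_1$ and of $\mathfrak{A}_2$ on $\calH_2$. The commutation theorem~\cite[Theorem~IV.5.9]{Tak79} states that the commutant of a tensor product of von Neumann algebras is the tensor product of their commutants. So $\bar A$ lies in the von Neumann algebra generated by $\mathfrak{A}_1 \otimes \mathfrak{A}_2$.

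Let $\mathfrak{C} \subseteq \mathfrak{A}$ be the $C^*$-algebra generated by $\mathfrak{A}_1 \otimes \mathfrak{A}_2$. It preserves $\calH_1 \otimes \calH_2$. By Kaplansky's density theorem~\cite[Theorem~II.4.8]{Tak79}, some bounded net in $\mathfrak{C}$ converges weakly to $\bar A$ on this space. Along this net the value of every $R^{(j)}$, and hence that of $R$, converges to its value at $A_B$. Since $\langle A_B,R \rangle \neq 0$, the functional $R$ does not vanish on $\mathfrak{C}$, and so it does not vanish on all product tests.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:product}]
If the theorem fails, then there are sequences of forms $P$ and $Q$ of fixed nonzero bidegrees, with $\|P\|_1 = \|Q\|_1 = 1$ and $PQ=0$ in the ultraproduct.

Let $K$ be a form, and let $A_1,\ldots,A_t$ be tests of nonzero bidegrees. If their bidegrees add up to that of $K$, place them on the blocks of a partition $\pi$ of its legs and put
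\[ \chi^t_K(A_1,\ldots,A_t) = \langle A_1 \otimes \cdots \otimes A_t, K^\pi \rangle. \]
Otherwise, let this value be $0$. By the symmetry of $K$, this defines a symmetric multilinear function on the direct sum of the spaces of tests. A single block imposes no regularity condition, so $\chi^1_P$ and $\chi^1_Q$ are nonzero. Let $a$ and $b$ be the largest integers with $\chi^a_P \neq 0$ and $\chi^b_Q \neq 0$.

We compute $\chi^{a+b}_{PQ}(A_1,\ldots,A_{a+b})$. The form $PQ$ is the average of $P \otimes Q$ over all ways of assigning its legs to $P$ and to $Q$. By Lemma~\ref{lemma:lebesgue}, an assignment contributes $\langle \bigotimes_i A_i, P^{\pi_P} \otimes Q^{\pi_Q} \rangle$. Suppose that this is nonzero and that some block meets both $P$ and $Q$. Applying Lemma~\ref{lemma:split} to every such block, we obtain that $\chi_P^{a'} \neq 0$ and $\chi_Q^{b'} \neq 0$ for some $a'+b'>a+b$, which is impossible. So a nonzero contribution assigns whole blocks to each factor, and by maximality it assigns $a$ of them to $P$ and $b$ to $Q$. It follows that for some $c'>0$ and every $A$ in the direct sum,
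\[ \chi^{a+b}_{PQ}(A,\ldots,A) = c' \cdot \chi^a_P(A,\ldots,A) \cdot \chi^b_Q(A,\ldots,A). \]
The right-hand side is a product of two nonzero polynomial functions of $A$, whereas the left-hand side is identically zero. This is a contradiction.
\end{proof}

\section{Approximate Solutions of Quadratic Equations}\label{sec:3}

In this section, we study random vectors whose moments cannot be changed by cheap conditioning. We show that quadratic equations satisfied by such a vector have structured approximate solutions.

\subsection{Stable Random Vectors}

Let $\Lambda \to \infty$. A random vector $x$ with $|x| \leq 1$ is called $\Lambda$-stable if for every constant $j$,
\[ \max_{E \,:\, \Pr[E] \geq e^{-\Lambda}} \big\| \cov(x^{\otimes j} \mid E) - \cov(x^{\otimes j}) \big\|_1 = o(1). \]
It is called stable if it is $\Lambda$-stable for some $\Lambda \to \infty$. The latter property is preserved by changes that tend to $0$ in probability and by multiplication by a random scalar of modulus $1$.

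Stability implies concentration. Let $x_1,\ldots,x_n$ be independent and $\Lambda$-stable, and let $q$ be a bounded Hermitian form in $x_1^{\otimes j_1} \otimes \cdots \otimes x_n^{\otimes j_n}$, where $n$ and the exponents are constants. Then
\begin{equation}\label{eq:conc}
q = \E[q]+o(1) \quad \mbox{outside an event of probability } O(e^{-\Lambda}).
\end{equation}
Indeed, given $x_1,\ldots,x_{i-1}$, the quantity $\E[q \mid x_1,\ldots,x_i]$ is a bounded Hermitian form in $x_i^{\otimes j_i}$. It suffices to apply the definition to the events on which it deviates from its mean upwards and downwards.

\begin{lemma}\label{lemma:stable}
Let $r,\Lambda \to \infty$, and let $x$ be a random vector in the unit ball of a space of dimension at most $r$. Apart from an event of probability $o(1)$, the probability space can be partitioned into events of probability at least $\exp(-\Lambda \ln^3 r)$, such that $x$ is $\Lambda$-stable conditioned on any of them, uniformly over the parts.
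\end{lemma}

\begin{proof}
By adding a coordinate, assume that $|x|=1$. Put $j = \lfloor \ln^{1/4} r \rfloor$ and $t = \lceil \ln^2 r \rceil$, and write $\rho(A) = \cov(x^{\otimes j} \mid A)$. We refine a partition for $t$ rounds, starting with the whole space as the only active part.

In each round, from every active part $A$ we repeatedly remove subsets $A'$ with $\Pr[A'] \geq t^{-2}e^{-\Lambda}\Pr[A]$ and $\|\rho(A')-\rho(A)\|_1 > 1/j$, as long as possible. The removed sets are the active parts of the next round. If the remainder has probability below $t^{-2}\Pr[A]$, we discard it, and otherwise we declare it final. In a final part, every event of conditional probability at least $e^{-\Lambda}$ changes $\rho$ by at most $2/j$. By taking partial traces, the same holds for all lower tensor powers, so $x$ is $\Lambda$-stable there. Final parts have probability at least $(t^{-2}e^{-\Lambda})^t \geq \exp(-\Lambda \ln^3 r)$.

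The discarded parts have total probability at most $1/t$. To bound the parts that remain active, consider the sum $\sum_A \Pr[A] \Ent(\rho(A))$ over all the current parts. It lies in $[0,j\ln(r+1)]$. Splitting $A$ into parts $A'$ decreases it by $\sum_{A'} \Pr[A'] \Ent(\rho(A') \,\|\, \rho(A))$. By~(F3), each round therefore decreases it by at least $1/(2j^2)$ times the probability of the new active parts. This probability does not increase from round to round, so at the end it is at most $2j^3 \ln(r+1)/t = o(1)$.
\end{proof}

\subsection{Solutions and Certificates}

Let $H = H_1 \oplus \cdots \oplus H_g$ be a Hilbert space. Its polydisc is the set of $w = (w_1,\ldots,w_g)$ with $|w_h| \leq 1$ for all $h$. A system is a linear map $L$ on $H \otimes H$ with $\|L\| \leq 1$, and an $\eps$-solution is a point $w$ of the polydisc with $|L(w \otimes w)| \leq \eps$.

A homogeneous polynomial of degree $d$ on $H$ can be written as $p(w) = \sum_{\mathbf d} \langle \bigotimes_h w_h^{\otimes d_h}, p_{\mathbf d} \rangle$, where $\mathbf d = (d_1,\ldots,d_g)$ ranges over the multidegrees and $p_{\mathbf d} \in \bigotimes_h \Sym^{d_h} H_h$. Put $\|p\| = \sum_{\mathbf d} |p_{\mathbf d}|$ and $\|p\|_2^2 = \sum_{\mathbf d} |p_{\mathbf d}|^2$. The first norm is submultiplicative. A relation of size $R$ is a polynomial of the form
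\[ e_v(w) = \langle L(w \otimes w) \otimes w^{\otimes (d-2)}, v \rangle \quad \mbox{with } |v| \leq R. \]
Its product with a polynomial $p$ is a relation of size $R\|p\|$. The following lemma is a dimension-free approximate Nullstellensatz.

\begin{lemma}\label{lemma:null}
For all integers $g$ and $s$ and all $c,\eps \in (0,1]$, there exists $J$ with the following property. Let $L$ be a system, and let $z$ be a product of $s$ linear forms $\langle w_h,u \rangle$ with $|u| \leq 1$. Then either some $\eps$-solution satisfies $|z(w)| \geq c-\eps$, or $\|z^j-e\| \leq c^j$ for some $1 \leq j \leq J$ and some relation $e$ of size $J$.
\end{lemma}

\begin{proof}
Otherwise, take a sequence of counterexamples with $J \to \infty$. The $\ell_1$-sum over all $d$ of the ultraproducts of the spaces of polynomials of degree $d$ is a commutative unital Banach algebra. Consider its quotient by the closed ideal spanned by the relations of bounded size. Since the second alternative fails, the spectral radius of $z$ in the quotient is at least $c$. By Gelfand's theorem, there is a multiplicative linear functional $\chi$ of norm $1$ that vanishes on the relations and satisfies $|\chi(z)| \geq c$. On linear forms, $\chi$ is the evaluation at a point $w$ of the ultraproduct of the polydiscs. In particular, $\chi(z) = z(w)$.

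We claim that $\chi$ is the evaluation at $w$ on quadratic polynomials as well. Such a polynomial is given by a symmetric matrix $\xi$, say with $\|\xi\|_2 \leq 1$. For $t>0$, the singular values above $t$ contribute a bounded number of products of linear forms, on which the claim holds. So it suffices to show that $|\chi(\xi)| \leq gt$ whenever $\|\xi\| \leq t$.

The quantity $|\Sym(\xi^{\otimes k})|^2$ is the average, over the union of a fixed and a random perfect matching on $2k$ points, of a product over the cycles. A cycle of length $2l$ contributes $\tr((\xi\xi^*)^l) \leq t^{2l-2}$. Exposing the random matching edge by edge gives
\[ |\Sym(\xi^{\otimes k})|^2 \leq t^{2k} \cdot \prod_{i=0}^{k-1} \frac{t^{-2}+2i}{1+2i}, \]
and the last product grows polynomially in $k$. The norm of the $k$th power of our polynomial is at most $g^k |\Sym(\xi^{\otimes k})|$. Its spectral radius is thus at most $gt$, which proves the claim.

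Applying the claim to the relation $e_v$ with $v = L(w \otimes w)$, we obtain that $|L(w \otimes w)| = o(1)$. So the first alternative holds, a contradiction.
\end{proof}

For stable vectors, this alternative becomes a zero-one law.

\begin{corollary}\label{cor:01}
For all integers $g$ and $s$ and all $c,\eps \in (0,1]$, there exist constants $j$ and $R$ with the following property. Let $L$ be a system, and let $\mathbf{x} = (x_1,\ldots,x_n)$ consist of independent $\Lambda$-stable vectors. Let $z_{\mathbf x}$ be a product of $s$ linear forms $\langle w_h, Cx_i \rangle$, each with a deterministic contraction $C$. Then one of the following holds.
\begin{itemize}
\item[(a)] With probability $1-o(1)$, some $\eps$-solution satisfies $|z_{\mathbf x}(w)| \geq c-\eps$.
\item[(b)] Outside an event of probability $O(e^{-\Lambda})$, we have
\[ z_{\mathbf x}(w)^j = \langle \Phi(w), p_{\mathbf x} \rangle + \langle L(w \otimes w) \otimes w^{\otimes (js-2)}, v_{\mathbf x} \rangle, \]
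where $|p_{\mathbf x}| \leq (c+\eps)^j$ and $|v_{\mathbf x}| \leq R$, and $\Phi$ does not depend on $\mathbf x$ and maps the polydisc to a unit ball.
\end{itemize}
\end{corollary}

\begin{proof}
If $z^j = p+e$ as in Lemma~\ref{lemma:null}, with $\|p\| \leq c^j$, then $z^{jk}-p^k$ is a relation of size $kJ$. We may therefore fix one multiple $j \geq 2$ of $J!$, so large that $2(js+1)^{g/2}c^j \leq (c+\eps)^j$, and use relations of size $R_0 = jJ$. Define
\[ q(\mathbf x) = \min_v \Big( \|z_{\mathbf x}^j-e_v\|_2^2 + c^{2j} R_0^{-2} |v|^2 \Big). \]
This is a bounded Hermitian form in a tensor product of powers of the vectors $x_i$. If~(a) fails, then $q \leq 2c^{2j}$ on a non-negligible event. By~\eqref{eq:conc}, we then have $q \leq 4c^{2j}$ outside an event of probability $O(e^{-\Lambda})$. This gives~(b) with $R = 2R_0$ and $\Phi(w) = (js+1)^{-g/2} \bigoplus_{\mathbf d} \bigotimes_h w_h^{\otimes d_h}$.
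\end{proof}

\subsection{Local Solutions}

For a tuple $\mathbf x$ and a set $S$ of indices, let $x_S$ denote the restriction of $\mathbf x$ to $S$. For a family of vectors $a = (a_S)$ indexed by sets, put
\[ \omega_U(a) = \sum_{S_1 \cup S_2 = U} a_{S_1} \otimes a_{S_2}. \]

\begin{proposition}\label{prop:local}
Fix $\tau \in (0,\frac14]$, $f>0$, $\eps>0$, and integers $N \geq 5$ and $k \geq 1$. Let $r \to \infty$, and let $x$ be an $r^\tau$-stable random unit vector in a space $V$ of dimension at most $r$. Let $W \subseteq V \otimes V$ be a subspace with $\E[\dist(x \otimes x,W)^2] = o(1)$, and let $\sigma_1,\ldots,\sigma_k$ be positive semidefinite operators of trace at most $1$ with $F(\cov x,\sigma_l) \geq f$. Then there exist independent random variables $x_1,\ldots,x_N$ and functions $a_S(x_S)$, $S \subseteq [N]$, with values in the unit ball of $V$, such that
\begin{enumerate}
\item $\sum_S \max |a_S|^2 \leq 2$,
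\item on a non-negligible event, $\dist(\omega_U(a),W) \leq \eps$ for all $U \subseteq [N]$, and
\item the vectors $\hat a_i = (a_\emptyset+a_{\{i\}})/2$ are stable, and the geometric mean of $F(\cov \hat a_i,\sigma_l)$ over $i \in [N]$ and $l \in [k]$ is at least $f^2 N^{-2/\tau}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $\rho = \cov x$. By Lemma~\ref{lemma:filter}, choose $0 \preceq C_l \preceq I$ with $C_l \rho C_l \preceq \sigma_l$ and $\tr(\rho C_l) \geq f^2/4$. Let $x_1,\ldots,x_N$ be independent copies of $x$, and put
\[ z_{\mathbf x}(w) = \prod_{i,l} \langle w, C_l x_i \rangle, \qquad \lambda = f^2/5, \qquad c = \tfrac14 \big( \lambda N^{-3/(2\tau)} \big)^{kN}. \]

\paragraph*{A Correlated Solution.}
Apply Corollary~\ref{cor:01} with $g=1$, with $L$ the projection onto $W^\perp$, and with any constant error smaller than $c$. We show that~(b) is impossible. By~\eqref{eq:conc} and our assumption, there is an event $G$ of probability $1-o(1)$ on which $\dist(x \otimes x,W) = o(1)$ and $\langle C_l x,x \rangle \geq \lambda$ for all $l$. For a multiple $t \leq r^{\tau/2}$ of $j$, consider the kernel $K_t(x,\mathbf x) = z_{\mathbf x}(x)^t$ on $G \times G^N$. If~(b) holds, then after the exceptional tuples are removed, the kernel $z_{\mathbf x}(x)^j$ has $\gamma_2$ norm at most $(2c)^j+o(1) \leq (3c)^j$. Bounding the exceptional tuples by~(F1), we obtain that
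\begin{equation}\label{eq:upper}
\|K_t\|_1 \leq (3c)^t + O\big(e^{-r^\tau/2}\big).
\end{equation}

On the other hand, put $u(x) = \bigotimes_l C_l^{1/2}x$. Then $z_{\mathbf x}(x) = \prod_i \langle u(x),u(x_i) \rangle$, and $|u|^2 \geq \lambda^k$ on $G$. Let $\rho_t = \cov((u/|u|)^{\otimes t} \mid G)$ and $h(t) = \Ent(\rho_t)/t$, so that $0 \leq h(t) \leq k \ln r$. The marginals of $\rho_{Nt}$ on $N$ groups of $t$ factors equal $\rho_t$, hence $\Ent(\rho_{Nt} \,\|\, \rho_t^{\otimes N}) = Nt(h(t)-h(Nt))$. There are at least $\tau \ln r/(3 \ln N)$ values $t = j,jN,jN^2,\ldots$ below $r^{\tau/2}$, so one of them satisfies $h(t)-h(Nt) \leq 3k (\ln N)/\tau$. For this value, (F1) and (F3) give
\[ \|K_t\|_1 \geq \lambda^{kNt} \cdot F(\rho_{Nt},\rho_t^{\otimes N}) \geq \big( \lambda N^{-3/(2\tau)} \big)^{kNt} = (4c)^t. \]
Since $t \leq r^{\tau/2}$, this contradicts~\eqref{eq:upper}.

Thus~(a) holds for every small constant error. Letting the error tend to $0$ slowly, we obtain a function $\psi(\mathbf x)$ with $|\psi| \leq 1$, such that with probability $1-o(1)$,
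\begin{equation}\label{eq:psi}
\dist(\psi \otimes \psi,W) = o(1) \quad \mbox{and} \quad |z_{\mathbf x}(\psi)| \geq c-o(1).
\end{equation}

\paragraph*{Decomposing the Solution.}
Consider the $L^2$ ultraproduct of the functions of $\mathbf x$ with values in $V$, or in $V \otimes V$. For $S \subseteq [N]$, let $P_S$ be the orthogonal projection onto the closed span of the functions $\theta(\mathbf x) v(x_S)$, where $\theta$ is a bounded scalar function and $v$ is a bounded vector function. This span is invariant under multiplication by bounded scalar functions and by bounded deterministic operators, and under their adjoints. Hence $P_S$ commutes with both kinds of multiplication.

For a bounded function $\phi$, let $\Pi_\delta$ be the spectral projection of $\cov(\phi \mid x_S)$ for $[\delta,\infty)$. Its rank is $O(1/\delta)$, so $\Pi_\delta \phi$ lies in the range of $P_S$. Moreover, $\E|\langle \phi-\Pi_\delta \phi, v(x_S) \rangle|^2 \leq \delta$ whenever $|v| \leq 1$. It follows that $P_S \phi = \lim_{\delta \to 0} \Pi_\delta \phi$. In particular, $P_S\phi$ has a bounded representative, and
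\begin{equation}\label{eq:pointwise}
\langle \phi-P_S\phi, v(x_S) \rangle \to 0 \quad \mbox{in probability, for every bounded } v.
\end{equation}

We deduce two identities. First, $P_TP_S = P_{S \cap T}$. Indeed, for $\phi = v(x_S)$, independence gives $\cov(\phi \mid x_T) = \cov(\phi \mid x_{S \cap T})$, so $P_T$ and $P_{S \cap T}$ agree on the range of $P_S$. Second, $P_S(\psi \otimes \psi) = P_S\psi \otimes P_S\psi$. The right-hand side lies in the range of $P_S$, and it differs from $\psi \otimes \psi$ by
\[ (\psi-P_S\psi) \otimes \psi + P_S\psi \otimes (\psi-P_S\psi). \]
Pair this difference with a bounded tensor $\xi(x_S)$. The singular values of $\xi$ below $\delta$ contribute $O(\delta)$, and the boundedly many others contribute $o(1)$ in probability by~\eqref{eq:pointwise}. So the difference is orthogonal to the range of $P_S$.

Now put $\psi_S = \sum_{T \subseteq S} (-1)^{|S \setminus T|} P_T \psi$, so that $P_U\psi = \sum_{S \subseteq U} \psi_S$. By the first identity, the functions $\psi_S$ are the images of $\psi$ under mutually orthogonal projections. These projections commute with scalar functions, so $\langle \psi_S,\psi_T \rangle \to 0$ in probability for $S \neq T$. By the second identity, $P_U\psi \otimes P_U\psi$ is close to $W$ for every $U$. Using M\"obius inversion, \eqref{eq:psi}, and~\eqref{eq:pointwise}, we conclude that with probability $1-o(1)$,
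\[ \sum_S |\psi_S|^2 \leq 1+o(1), \qquad \dist\big(\omega_U((\psi_S)_S),W\big) = o(1), \qquad \prod_{i,l} |\langle \psi_\emptyset+\psi_{\{i\}}, C_l x_i \rangle| \geq c-o(1). \]

\paragraph*{Fixing the Coefficients.}
Approximate each $\psi_S$, to a small constant accuracy, by a finite sum of terms $\theta(\mathbf x)v(x_S)$. Round all the coefficients $\theta(\mathbf x)$ and all the norms $|\psi_S|$. There are boundedly many outcomes, so one of them occurs on a non-negligible event $E$ on which the approximations are accurate. This outcome defines functions $a_S(x_S)$, which we may truncate in norm so that Item~1 holds. On $E$, they satisfy Item~2 and
\begin{equation}\label{eq:corr}
\prod_{i,l} |\langle \hat a_i,C_l x_i \rangle| \geq 2^{-kN} \cdot c/2.
\end{equation}

Apply Lemma~\ref{lemma:stable} to each $\hat a_i$ with $\Lambda = \ln r$. By averaging, we can restrict each $x_i$ to one of its parts so that $E$ remains non-negligible. The parts have probability at least $\exp(-\ln^4 r)$, so each $x_i$ remains stable, with covariance within $o(1)$ of $\rho$. By stability, (F1), and~(F2), the mean of $|\langle \hat a_i,C_l x_i \rangle|$ on any non-negligible event is at most $F(\cov \hat a_i,\sigma_l)+o(1)$. Hence this bound holds pointwise with probability $1-o(1)$. Evaluating~\eqref{eq:corr} at such a point of $E$, we find that the geometric mean in Item~3 is at least $f^2N^{-3/(2\tau)}/20-o(1) \geq f^2N^{-2/\tau}$.
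\end{proof}

\subsection{From Rare Solutions to Typical Ones}

The equations in Proposition~\ref{prop:local} hold only on an event of small constant probability, which need not have a product structure. We next show that local randomness makes them hold almost everywhere.

Assign to each summand $H_h$ of $H = H_1 \oplus \cdots \oplus H_g$ a set $S_h \subseteq [n]$, and let $x_1,\ldots,x_n$ be independent random variables. A local map is a function $w$ with values in the polydisc, such that $w_h$ depends only on $x_{S_h}$. In a randomized local map, $w_h$ may also depend on $(u_T)_{\emptyset \neq T \subseteq S_h}$, where the $u_T$ are additional independent random variables. We assume that $S_i = \{i\}$ for $i \in [n]$, and call $w_1,\ldots,w_n$ the anchors.

\begin{proposition}\label{prop:typical}
For all integers $n$ and $g$ and every $\eps>0$, there exists $\eps'>0$ with the following property. Let $w$ be a local map whose anchors are stable unit vectors, and suppose that $w$ is an $\eps'$-solution of a system $L$ on a non-negligible event. Then there exists a randomized local map $\tilde w$ with $\E|L(\tilde w \otimes \tilde w)| \leq \eps$, whose anchors are those of $w$ multiplied by scalars of modulus $1$.
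\end{proposition}

The proof uses many copies of each variable. Let $x_{i,t}$, for $i \in [n]$ and $t \in [m]$, be independent, with $x_{i,t}$ distributed as $x_i$. A cell of type $S \subseteq [n]$ is an element of $[m]^S$, viewed as a set of indices $(i,t)$. A cell of type $[n]$ is called a transversal. The group $\mathfrak{S}_m^n$ acts on the indices by permuting the second coordinate separately for each $i$. We identify $x_i$ with $x_{i,1}$.

\begin{lemma}\label{lemma:AH}
For all integers $n$ and $q$ and every $\delta>0$, the following holds for all sufficiently large $m$, whatever the distributions of the variables $x_i$. Consider a random coloring of the cells by $q$ colors, whose joint distribution with the variables $x_{i,t}$ is invariant under $\mathfrak{S}_m^n$. Let $c_S$ be the color of the cell $S \times \{1\}$. Then there exist independent variables $(u_T)_{T \subseteq [n]}$, independent of $x_{[n]}$, and functions $c'_S$ of $x_S$ and $(u_T)_{T \subseteq S}$, such that $(x_{[n]},(c_S)_S)$ and $(x_{[n]},(c'_S)_S)$ are within total variation distance $\delta$.
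\end{lemma}

\begin{proof}
We use induction on the size of a down-closed family $\calS$ of types outside of which the coloring is constant. There is nothing to prove if $\calS$ is empty. Otherwise, let $S$ be a maximal member of $\calS$.

Let $B_b$ be the set of indices $(i,t)$ with $t>m-b$. Let $\calD_b$ consist of the variables and the colors of the cells inside $(S \times \{1\}) \cup B_b$, except for $c_S$. The conditional Shannon entropy of $c_S$ given $\calD_b$ is non-increasing in $b$ and lies in $[0,\ln q]$. So for some $b \leq 4\delta^{-2}\ln q$, it drops by at most $\delta^2/4$ from $b$ to $b+1$. Define $\calD^+$ like $\calD_b$, with $[n] \times \{1\}$ in place of $S \times \{1\}$. Exchanging $(i,1)$ and $(i,m-b)$ for all $i \notin S$ fixes $c_S$ and $\calD_b$, and maps $\calD^+$ into $\calD_{b+1}$. Hence the mutual information of $c_S$ and $\calD^+$ given $\calD_b$ is at most $\delta^2/4$. By Pinsker's inequality, resampling $c_S$ from its distribution given $\calD_b$ changes the distribution of $(c_S,\calD^+)$ by at most $\delta/2$.

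Recolor every cell that avoids $B_b$ and whose type lies in $\calS \setminus \{S\}$ by the list of the colors of all its extensions by indices of $B_b$, including the cell itself. Give the other cells that avoid $B_b$ a constant color. The number of new colors is bounded in terms of $n$, $q$, and $\delta$. For every value of the variables in $B_b$, apply the induction hypothesis to the new coloring with error $\delta/2$, and include this value in $u_\emptyset$. Since $S$ is maximal, $\calD_b$ is determined by $x_S$, the variables in $B_b$, and the new colors of the cells $T \times \{1\}$ with $T \subsetneq S$. We can therefore use $u_S$ to sample $c'_S$ from these data.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:typical}]
Choose a small $\lambda>0$, then a large $m$, and then a small $\eps'$. The constants implicit in the $O(\cdot)$ notation depend only on $n$ and $g$.

\paragraph*{Solving Many Copies.}
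Consider the system with a variable $w_{h,e} \in H_h$ for every $h$ and every cell $e$ of type $S_h$, which imposes $m^{-n/2}L$ on each transversal. Let $z$ be the product, over all $i \in [n]$ and $t \in [m]$, of the linear forms $\langle w_{i,t}, w_i(x_{i,t}) \rangle$. Apply Corollary~\ref{cor:01} with the error $\delta = \lambda m^{-n/2}$ and with $c = 1-2\delta$.

Let $p$ be the probability that $w$ is an $\eps'$-solution. By repeated use of H\"older's inequality, it is an $\eps'$-solution on all the transversals simultaneously with probability at least $p^{m^n}$. In that case, we get an $\eps'$-solution of the large system with $z=1$. For a sufficiently small $\eps'$, this is incompatible with~(b). So with probability $1-o(1)$, the large system has a $\delta$-solution with $|z| \geq 1-3\delta$.

Choose such a solution when it exists, and choose zero otherwise. By permuting the indices at random before the choice and undoing the permutation afterwards, we make the joint distribution invariant under $\mathfrak{S}_m^n$. Let $y$ be the restriction of the chosen solution to the transversal $[n] \times \{1\}$. Then $\E|L(y \otimes y)| \leq \lambda$, and $\E|\langle y_i,w_i \rangle| \geq 1-O(\lambda)$ for all $i \in [n]$.

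\paragraph*{Reducing the Dimension.}
We find subspaces $Y_h(x_{S_h}) \subseteq H_h$ with $w_i \in Y_i$, of dimension bounded in terms of $\lambda$ and $g$, such that the projections $\bar y_h$ of $y_h$ onto them satisfy
\begin{equation}\label{eq:project}
\E|L(\bar y \otimes \bar y)|^2 = O(\lambda).
\end{equation}
Start with the lines spanned by the anchors, and with $Y_h = 0$ for $h>n$. Given the current subspaces, put $\xi = L^*L(\bar y \otimes \bar y)$, so that
\[ |L(\bar y \otimes \bar y)|^2 \leq |\langle \bar y \otimes \bar y - y \otimes y, \xi \rangle| + O(|L(y \otimes y)|). \]
In the definition of $\xi$, round the coordinates of $\bar y$ in fixed orthonormal bases of the spaces $Y_h(x_{S_h})$, with total error at most $\lambda$. Then discard the singular values of $\xi$ that are smaller than $\lambda$. Both changes affect the inner product by $O(\lambda)$, and $O(\lambda^{-2})$ singular values remain. Let $\mathcal V$ list the remaining singular vectors, as functions of $x_{[n]}$, for all the possible roundings. Its length $q$ is bounded in terms of $\lambda$, $g$, and the current dimensions, and
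\begin{equation}\label{eq:list}
\E|L(\bar y \otimes \bar y)|^2 \leq O(\lambda) + O(\lambda^{-2}) \cdot \sum_h \E \Big[ \max_{v \in \mathcal V} |\langle y_h-\bar y_h,v_h \rangle| \Big].
\end{equation}

Let $\Gamma_h = \sum_{v \in \mathcal V} \cov(v_h \mid x_{S_h})$. Add to $Y_h$ the at most $q\lambda^{-6}$ eigenvectors of $\Gamma_h$ whose eigenvalues are at least $\lambda^6$, and let $\bar y'$ denote the new projections. The vector $\Delta = y_h-\bar y'_h$ is common to all the transversals that contain $S_h \times \{1\}$. By invariance, $\E \sum_v |\langle \Delta,v_h \rangle|^2 = \E \langle \hat\Gamma \Delta,\Delta \rangle$, where $\hat\Gamma$ is the average of $\sum_v v_hv_h^*$ over these transversals. Given $x_{S_h}$, two terms of this average are independent unless their transversals share a further index. Hence $\E\|\hat\Gamma-\Gamma_h\|_2^2 \leq q^2n/m$, and for a large $m$,
\[ \E \sum_{v \in \mathcal V} |\langle y_h-\bar y'_h,v_h \rangle|^2 \leq \lambda^6+q\sqrt{n/m} \leq 2\lambda^6. \]
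If $\E|\bar y'-\bar y|^2 \leq \lambda^6$, then~\eqref{eq:list} gives~\eqref{eq:project} for the current subspaces. Otherwise, passing to the enlarged subspaces increases $\E|\bar y|^2$ by more than $\lambda^6$, which can happen at most $g\lambda^{-6}$ times. Note that the resulting bound on the dimensions does not depend on $m$.

\paragraph*{The Local Rule.}
Color every cell $e$ of type $S$ by the coordinates of the projections of the vectors $w_{h,e}$, for $S_h=S$, onto the corresponding subspaces. The coordinates are rounded towards zero with total error at most $\lambda$. The number of colors is bounded independently of $m$, so Lemma~\ref{lemma:AH} applies with error $\lambda$. Decode the colors $c'_S$ into vectors, and fix $u_\emptyset$ by averaging. This gives a randomized local map $\tilde w$ with $\E|L(\tilde w \otimes \tilde w)|^2 = O(\lambda)$ and $\E|\langle \tilde w_i,w_i \rangle| \geq 1-O(\lambda)$ for all $i \in [n]$. Finally, replace each $\tilde w_i$ by the nearest multiple of $w_i$ by a scalar of modulus $1$. This changes it by $O(\sqrt\lambda)$ in $L^2$, so the proposition follows for a sufficiently small $\lambda$.
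\end{proof}

\section{Large Monochromatic Rectangles}\label{sec:4}

All the results stated in the introduction follow from the next theorem.

\begin{theorem}\label{thm:General}
Fix $\tau>0$, let $r \to \infty$, and let $x$ and $y$ be $r^\tau$-stable random unit vectors in a space of dimension at most $r$. If the kernel $\langle x,y \rangle^2$ has trace norm $o(1)$, then so does the kernel $\langle x,y \rangle$.
\end{theorem}

We first derive those results, and then prove the theorem.

\subsection{From Theorem~\ref{thm:General} to Protocols}

We need two known results.

\begin{theorem}[{\cite[Theorem~1.1]{BHT}}]\label{thm:BHT}
Every Boolean matrix $M$ with $\gamma_2(M) \leq \gamma$ has a monochromatic rectangle of density at least $2^{-O(\gamma^3)}$.
\end{theorem}

\begin{theorem}[\cite{NW95}, see also~\cite{Lov16}]\label{thm:NW}
Suppose that for every $r$, every Boolean matrix of rank at most $r$ has a monochromatic rectangle of density at least $2^{-c(r)}$. Then every Boolean matrix $M$ of rank $r \geq 2$ satisfies $D(M) \leq O\big(\log^2 r+\sum_{0 \leq i \leq \log_2 r} c(r/2^i)\big)$.
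\end{theorem}

\begin{proof}[Proof of Theorems~\ref{thm:IntroCC} and~\ref{thm:IntroRect}]
Fix $\eps>0$. We claim that for some constant $C$, every matrix $B$ of rank $r$ with entries $\pm1$ has a rectangle of density at least $\exp(-Cr^\eps)$ whose $\gamma_2$ norm is at most $C$. Applied to the matrix with entries $1-2M(x,y)$, the claim gives Theorem~\ref{thm:IntroRect} by Theorem~\ref{thm:BHT}, and then Theorem~\ref{thm:IntroCC} by Theorem~\ref{thm:NW}.

Suppose that there is a sequence of counterexamples with $C \to \infty$. Since $1 \leq \gamma_2(B) \leq \sqrt r$ for every sign matrix of rank $r$~\cite{LMSS07}, we have $r \to \infty$. Let $\Gamma_t$ be the least $\gamma_2$ norm of a rectangle of density at least $\exp(-tr^{\eps/2})$. Some integer $0 \leq t \leq \log_2 r$ satisfies $\Gamma_{t+1} \geq \Gamma_t/2$, and our assumption gives $\Gamma_t \to \infty$.

On a rectangle that attains $\Gamma_t$, write $B = \Gamma_t \langle x,y \rangle$, where $x$ and $y$ are vectors in the unit ball of $\R^r$ associated with a uniformly random row and column. By adding one coordinate for each side, we make them unit vectors. Apply Lemma~\ref{lemma:stable} with $\Lambda = (r+2)^{\eps/4}$, and restrict each of $x$ and $y$ to one of its parts. The kernel $\langle x,y \rangle^2$ is the constant $\Gamma_t^{-2} = o(1)$. Hence, by Theorem~\ref{thm:General}, $F(\cov x,\cov y) = o(1)$.

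By Lemma~\ref{lemma:filter} and Markov's inequality, there exists $\Theta$ such that $|\Theta^{1/2}x| = o(1)$ for at least half of the remaining rows and $|\Theta^{-1/2}y| = o(1)$ for at least half of the remaining columns. They form a rectangle of $\gamma_2$ norm $o(\Gamma_t)$ and density at least $\exp(-(t+1)r^{\eps/2})$. This contradicts the choice of $t$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:Intro}]
For the first item, take an optimal protocol for the adjacency matrix and color each vertex $v$ by the transcript on the input $(v,v)$. If $u$ and $v$ have the same color, then $(u,v)$ lies in the same monochromatic rectangle as $(v,v)$, so $u$ and $v$ are not adjacent.

For the second item, let $M$ be the Boolean matrix that indicates the non-orthogonal pairs of $\calA$. It is obtained by applying a polynomial of degree less than $s$ to the entries of the Gram matrix. Its rank over $\Fset$, which equals its rank over $\R$, is thus at most $(d+1)^s$. By Theorem~\ref{thm:IntroCC}, the same coloring partitions $\calA$ into $2^{O(d^\eps)}$ sets of pairwise non-orthogonal vectors, and each of them has size at most $k$.
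\end{proof}

\subsection{Proof of Theorem~\ref{thm:General}}

The contradiction will come from the following identity. For integers $\ell,\ell' \geq 0$ and $n_0$, consider variables $p_{S,S'}$ indexed by the sets $S,S' \subseteq [n_0]$ with $|S|=\ell$ and $|S'|=\ell'$. For $U,U' \subseteq [n_0]$ with $|U|=2\ell$ and $|U'|=2\ell'$, put
\[ Q_{U,U'}(p) = \sum_{S \subseteq U,\, S' \subseteq U'} p_{S,S'} \cdot p_{U \setminus S,\,U' \setminus S'}. \]

\begin{lemma}\label{lemma:identity}
If $n_0$ is sufficiently large in terms of $\ell$ and $\ell'$, then some power of $\prod_{S,S'} p_{S,S'}$ lies in the ideal generated over $\Cset$ by the polynomials $Q_{U,U'}$.
\end{lemma}

\begin{proof}
By Hilbert's Nullstellensatz, it suffices to show that these polynomials have no common zero all of whose coordinates are nonzero. Given such a point, divide the complex plane into eight equal sectors, and color $(S,S')$ by the sector of $p_{S,S'}$. By the product Ramsey theorem (see, e.g.,~\cite{GRS90}), there exist $U$ and $U'$ on which the color is constant. All the terms of $Q_{U,U'}(p)$ are then nonzero and lie in a sector of angle $\pi/2$, so their sum is nonzero.
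\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:General}]
We may assume that $\tau \leq 1/4$. Let $V$ be the ambient space, and suppose for contradiction that $F(\cov x,\cov y) \geq f$ for a constant $f>0$. Since $F(\cov(x^{\otimes 2}),\cov(y^{\otimes 2})) = o(1)$, Lemma~\ref{lemma:filter} gives a subspace $W \subseteq V \otimes V$ with
\[ \E[\dist(x \otimes x,W)^2] = o(1) \quad \mbox{and} \quad \E[\dist(y \otimes y,W^\perp)^2] = o(1). \]

\paragraph*{The Parameters.}
Put $\mu = 36/\tau$, $\ell_0 = \lceil 4(\mu+2) \rceil$, and $\theta = 1/(8\ell_0^2)$. Choose $n_0 \geq 2\ell_0$ so that Lemma~\ref{lemma:identity} holds for all $\ell,\ell' \leq \ell_0$. Let $d$ be an upper bound on the degrees of the monomials that it provides, and put $\delta = \theta/(2d)$. By the product Ramsey theorem, choose $n$ with the following property. For every coloring of the pairs $(S,S')$ of subsets of $[n]$ by $\lceil (\mu+3)/\delta \rceil+1$ colors, there exist sets $I$ and $I'$ of size $n_0$, such that for $S \subseteq I$ and $S' \subseteq I'$ the color depends only on $|S|$ and $|S'|$. Finally, let $N$ be a constant that is sufficiently large in terms of $f$ and all these parameters.

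\paragraph*{Profiles.}
For $S,S' \subseteq [n]$, put
\[ \kappa_0(S,S') = \max\big( N^{-(|S|+|S'|)/4},\, N^{-\mu-3} \big). \]
A profile is a function $\kappa \geq N^{-\mu-3}$ such that each ratio $\kappa_0(S,S')/\kappa(S,S')$ lies in $\{1,2,4,\ldots\}$. There are finitely many profiles. An $\eps$-realization of $\kappa$ consists of the following data.
\begin{enumerate}
\item Numbers $t_i,t'_i \in [0,2]$ for $i \in [n]$, and operators $A_{S,S'}$ and $A'_{S,S'}$ on $V$ of norm at most $N^{n+\mu+4}$, such that $\langle u,v \rangle = \kappa(S,S') \cdot \langle A_{S,S'}u,A'_{S,S'}v \rangle$ for all $u,v \in V$.
\item A local map with anchors $\alpha_i$ and with components $a_S$ and $a_{S,S'}$ that depend on the variables in $S$. On a non-negligible event, it satisfies up to an error of $\eps$ all the equations
\begin{equation}\label{eq:sysA}
\omega_U(a) \in W, \qquad a_{S,S'} = A_{S,S'}a_S, \qquad a_\emptyset+a_{\{i\}} = t_i\alpha_i.
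\end{equation}
\item A second local map, on its own probability space, with anchors $\beta_i$ and with components $b_{S'}$ and $b_{S,S'}$ that depend on the variables in $S'$. In the same sense, it satisfies
\begin{equation}\label{eq:sysB}
\omega_{U'}(b) \in W^\perp, \qquad b_{S,S'} = A'_{S,S'}b_{S'}, \qquad b_\emptyset+b_{\{i\}} = t'_i\beta_i.
\end{equation}
\end{enumerate}
We further require that the anchors be stable unit vectors with
\begin{equation}\label{eq:anchors}
t_i t'_k \cdot F(\cov \alpha_i,\cov \beta_k) \geq N^{-\mu} \quad \mbox{for all } i,k \in [n].
\end{equation}
A profile is called feasible if it has an $\eps$-realization for every $\eps>0$.

\paragraph*{The Profile $\kappa_0$ Is Feasible.}
Apply Proposition~\ref{prop:local} to $y$ and $W^\perp$ with the single operator $\cov x$, obtaining a family $(b_{S'})$. Since $f^2N^{-2/\tau} \geq N^{-4/\tau}$ and fidelities are at most $1$, at least half of the indices $k \in [N]$ satisfy $F(\cov \hat b_k,\cov x) \geq N^{-8/\tau}$. Call these indices good. Now apply the proposition to $x$ and $W$ with the operators $\cov \hat b_k$ of the good indices, obtaining a family $(a_S)$. The geometric mean is at least $N^{-18/\tau}$, so at least half of the pairs $(i,k)$ with $k$ good satisfy $F(\cov \hat a_i,\cov \hat b_k) \geq N^{-\mu}$.

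Pick $n$ indices $i$ and $n$ good indices $k$ uniformly and independently. By H\"older's inequality, all the $n^2$ pairs satisfy the last bound with probability at least $2^{-n^2}$. For $s \geq 1$, at most $2N^{s/2}$ sets $S$ of size $s$ have $\max|a_S|>N^{-s/4}$, and the same holds for $(b_{S'})$. The probability that the chosen indices contain such a set or a repetition is thus $O_n(N^{-1/2})$. So we can choose $n$ distinct indices on each side for which all the pairs satisfy the fidelity bound, and for whose subsets $|a_S| \leq N^{-|S|/4}$ and $|b_{S'}| \leq N^{-|S'|/4}$. Identify each of the two chosen sets with $[n]$.

Take $A_{S,S'} = N^{|S|/4}I$ and $A'_{S,S'} = \kappa_0(S,S')^{-1}N^{-|S|/4}I$. They map $a_S$ and $b_{S'}$ into the unit ball. By~\eqref{eq:conc}, the norm of $2\hat a_i$ is concentrated around a number $t_i$, which is bounded away from $0$ by the fidelity bound. Let $\alpha_i$ be the direction of $\hat a_i$, and define $t'_i$ and $\beta_i$ similarly. This is an $\eps$-realization of $\kappa_0$.

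\paragraph*{A Minimal Profile.}
Fix a feasible profile $\kappa$ that is minimal in the pointwise order. We will show that one of its values can be halved.

A linear equation $\Psi(w)=0$ can be written as $\Psi(w) \otimes \Psi(w)=0$. So each of~\eqref{eq:sysA} and~\eqref{eq:sysB} is a system, up to a constant normalization. By Proposition~\ref{prop:typical}, for every $\eps>0$ there is a realization by randomized local maps in which all the equations hold up to an error of $\eps$ in $L^2$. It still satisfies~\eqref{eq:anchors}. Let $\Omega$ and $\Omega'$ be the probability spaces of the two maps, and consider the kernels $K_{S,S'} = \langle a_S,b_{S'} \rangle$ on $\Omega \times \Omega'$. By~(F1) and the equations, their pointwise products satisfy
\begin{align}
\|K_{S,S'}\|_1 &\leq \kappa(S,S')+O_N(\eps), \label{eq:K1}\\
\|K_{S_1,S'_1} \cdot K_{S_2,S'_2}\|_1 &\leq \kappa(S_1,S'_1)\,\kappa(S_2,S'_2)+O_N(\eps), \label{eq:K2}\\
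\Big\| \sum_{S_1 \cup S_2 = U,\ S'_1 \cup S'_2 = U'} K_{S_1,S'_1} \cdot K_{S_2,S'_2} \Big\|_1 &= \big\| \langle \omega_U(a),\omega_{U'}(b) \rangle \big\|_1 = O_N(\eps). \label{eq:K3}
\end{align}
From now on, $\eps$ is sufficiently small in terms of $N$. By~\eqref{eq:anchors} and~\eqref{eq:K1}, for all $i$ and $k$, one of the four values $\kappa(S,S')$ with $S \subseteq \{i\}$ and $S' \subseteq \{k\}$ is at least $N^{-\mu}/5$.

\paragraph*{The Leading Terms.}
By the choice of $n$, there exist sets $I$ and $I'$ of size $n_0$ and numbers $e(s,s')$, such that for all $S \subseteq I$ and $S' \subseteq I'$,
\[ N^{-e(|S|,|S'|)-\delta} < \kappa(S,S') \leq N^{-e(|S|,|S'|)}. \]
We restrict attention to such sets. Let $(\ell,\ell')$ minimize $e(s,s')-\theta(s^2+s'^2)$ over $0 \leq s,s' \leq 2\ell_0$, and put $e = e(\ell,\ell')$. Some $s,s' \leq 1$ satisfy $e(s,s') \leq \mu+1/2$, and the subtracted term is at most $1$, so $e \leq \mu+3/2$. Call $(S,S')$ leading if $|S|=\ell$ and $|S'|=\ell'$. Leading pairs satisfy $\kappa(S,S')>N^{-\mu-2}$. Since $\kappa \leq \kappa_0$, it follows that $\ell+\ell' \leq \ell_0$.

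Consider~\eqref{eq:K3} with $|U|=2\ell$ and $|U'|=2\ell'$. For a term with $|S_i|=s_i$ and $|S'_i|=s'_i$, the choice of $(\ell,\ell')$ gives
\[ e(s_1,s'_1)+e(s_2,s'_2) \geq 2e+\theta(s_1^2+s_2^2-2\ell^2)+\theta(s_1'^2+s_2'^2-2\ell'^2). \]
We have $s_1+s_2 \geq 2\ell$ and $s'_1+s'_2 \geq 2\ell'$, so the right-hand side is at least $2e+\theta$ unless both pairs are leading. Together with~\eqref{eq:K2}, this implies that
\begin{equation}\label{eq:lead}
\|Q_{U,U'}(K)\|_1 = O(N^{-2e-\theta}).
\end{equation}
Here and below, the implicit constants do not depend on $N$.

We now pass from kernels to forms. Write $\Omega = \prod_{\emptyset \neq T \subseteq [n]} \Omega_T$, where $\Omega_T$ carries $u_T$, and $\Omega_{\{i\}}$ also carries the $i$th variable of the local map. Let $L^2_0(\Omega_T)$ denote the functions of mean zero. Then $L^2(\Omega)$ is the orthogonal sum, over all families $\calS$ of sets $T$, of the spaces $\bigotimes_{T \in \calS} L_0^2(\Omega_T)$. Let $\mathcal T = \Cset\mathbf{1} \oplus \bigoplus_T L^2_0(\Omega_T)$, and for $p \geq 2^n$ define $J_p : L^2(\Omega) \to \Sym^p \mathcal T$ by
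\[ J_p\Big( \bigotimes_{T \in \calS} \phi_T \Big) = \Sym\Big( \mathbf{1}^{\otimes(p-|\calS|)} \otimes \bigotimes_{T \in \calS} \phi_T \Big). \]
This map sends distinct summands to orthogonal subspaces, and it scales each summand by a factor between $(p!)^{-1/2}$ and $1$. Moreover, $J_p(\phi)J_p(\phi') = J_{2p}(\phi\phi')$ whenever $\phi$ and $\phi'$ depend on disjoint sets of factors $\Omega_T$.

Fix $p=2^n$, and apply $J_p$ and its analogue for $\Omega'$ to the two sides of $K_{S,S'}$. We obtain a form $\hat K_{S,S'}$ of bidegree $(p,p)$, whose trace norm is that of $K_{S,S'}$ up to a constant factor. In each term of $Q_{U,U'}(K)$, the two kernels depend on disjoint sets of factors on both sides. Hence~\eqref{eq:K1} and~\eqref{eq:lead} give, for the leading pairs,
\[ \|\hat K_{S,S'}\|_1 = O(N^{-e}) \quad \mbox{and} \quad \|Q_{U,U'}(\hat K)\|_1 = O(N^{-2e-\theta}). \]

Substitute these forms into the identity of Lemma~\ref{lemma:identity}, which we may take to be homogeneous of some degree $d_0 \leq d$. It shows that a product of $d_0$ of the leading forms has trace norm $O(N^{-d_0e-\theta})$. By Theorem~\ref{thm:product}, some leading pair satisfies
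\[ \|K_{S,S'}\|_1 = O(N^{-e-\theta/d}) = O(N^{-\delta}) \cdot \kappa(S,S') \leq \kappa(S,S')/100, \]
where the last inequality holds because $N$ is large.

\paragraph*{Improving the Profile.}
Write $\kappa_* = \kappa(S,S')$ for this pair. Apply Item~\ref{itm:Theta} of Lemma~\ref{lemma:filter} to $\cov a_S$ and $\cov b_{S'}$ with the parameter $\kappa_*/100$, and put
\[ A = (2/\kappa_*)^{1/2} \cdot \Theta^{1/2} \quad \mbox{and} \quad A' = (2/\kappa_*)^{1/2} \cdot \Theta^{-1/2}. \]
These operators have norm at most $15/\kappa_* \leq N^{\mu+4}$, and $\langle u,v \rangle = (\kappa_*/2) \langle Au,A'v \rangle$ for all $u$ and $v$. Furthermore, $\E|Aa_S|^2$ and $\E|A'b_{S'}|^2$ are at most $2/25$.

Replace $A_{S,S'}$ and $A'_{S,S'}$ by $A$ and $A'$. Replace $a_{S,S'}$ and $b_{S,S'}$ by the points of the unit ball that are nearest to $Aa_S$ and $A'b_{S'}$. By Markov's inequality, each of~\eqref{eq:sysA} and~\eqref{eq:sysB} now holds up to an error of $O_n(\eps)$ with probability at least $1/2$. Fix the variables $u_T$ so that this remains true. The anchors are still stable and satisfy~\eqref{eq:anchors}, because they were only multiplied by scalars of modulus $1$.

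We have obtained an $O_n(\eps)$-realization of the function that results from $\kappa$ by halving its value at $(S,S')$. This function is a profile, since $\kappa_*>N^{-\mu-2}$. There are finitely many pairs, so one of them occurs for arbitrarily small values of $\eps$, and the corresponding profile is feasible. This contradicts the minimality of $\kappa$.
\end{proof}

\end{document}
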